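\documentclass[11pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin = 0.9in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\zb}{\bar z}

\begin{document}

\title[Total curvature and compactness for Hitchin's equations]{\bf Total curvature and compactness for Hitchin's equations in arbitrary rank}
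\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact Riemann surface of genus $g \geq 2$. As a solution of Hitchin's equations on $X$ goes to infinity in the moduli space, its curvature may blow up where eigenvalues of the Higgs field collide. The known estimates control this blow-up in rank two and along special rays, but not for general sequences in higher rank.

We prove that the curvature of every solution of rank $n$ has $L^1$-norm at most $Cn^5(g-1)$, where $C$ is an absolute constant. The corresponding bound holds for tame and wild harmonic bundles, and on projective manifolds of any dimension. The proof rewrites Hitchin's equations as a system of Dirac-Higgs equations on the cameral cover. As an application, we show that any sequence of solutions subconverges away from finitely many points, at each of which the curvature leaves an atom of finite mass.
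\end{abstract}

\maketitle

{
  \hypersetup{linkcolor=black}
  \setcounter{tocdepth}{2}
  \tableofcontents
}

\section{Introduction}

\subsection{Background}

Hitchin's equations \cite{hitchin_self} ask for a Hermitian metric $h$ on a Higgs bundle $(E,\phi)$ over a Riemann surface whose Chern curvature satisfies
\begin{equation}
\label{eq hitchin intro}
F_h + [\phi, \phi^*] = 0.
\end{equation}
The solutions are called \textit{harmonic bundles}. On a compact surface they correspond to semisimple local systems, and to equivariant harmonic maps into symmetric spaces \cite{corlette, donaldson, hitchin_self, simpson_vhs}. Although \eqref{eq hitchin intro} is a reduction of the instanton equations, it does not inherit their topological energy bound: the $L^2$-norms of both $\phi$ and $F_h$ are unbounded on the moduli space.

This difficulty is shared by many gauge theories with a scalar field. It is the subject of the compactness theory begun by Taubes \cite{taubes_psl} and developed by Haydys-Walpuski, Walpuski-Zhang and He \cite{HW, WZ, he}, in which connections converge away from a singular set of codimension two. The norm of the curvature that is invariant under rescaling transverse to such a set is the $L^1$-norm, and an a priori bound on it is what one needs for the curvature to have a limit \textit{across} the singular set. Such bounds are scarce. Doan \cite{doan} obtains convergence of the curvature to a sum of point masses for abelian vortices on a surface. For abelian Seiberg-Witten systems in dimension four, Taubes \cite[Proposition 5.2]{taubes_sw} gives an $L^1$-estimate that grows with the size of the spinor.

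For Hitchin's equations on a compact surface, a bound is known in two extreme cases. In rank two, $|F_h|$ is a multiple of the area form of a harmonic map to hyperbolic $3$-space, which is controlled by the Gauss-Bonnet formula (see for instance \cite{DT}). For nilpotent $\phi$, the Schwarz lemma bounds $\phi$ itself \cite{simpson_noncompact}. Beyond these cases, attention has centred on rays $(E,t\phi)$ with $t \to \infty$. Mochizuki \cite{mochizuki} shows that the curvature decays exponentially away from the zeros of the discriminant, with related estimates due to Collier-Li and Sagman-Smillie \cite{CL, SS}. Mazzeo-Swoboda-Weiss-Witt, Fredrickson and Mochizuki-Szab\'o \cite{MSWW, fredrickson, MS} describe the solutions near those zeros when the spectral curve is smooth, while He-Mazzeo-Na-Wentworth \cite{HMNW} study the degenerate spectral curves in rank two.

The constants in these asymptotic results depend on the spectral curve. In rank $n \geq 3$, the eigenvalues of $\phi$ can separate at many different rates, ramification points can merge, and a part of $\phi$ can stay nilpotent. Moreover, the area of the harmonic map is then unbounded. This leaves the following question, which to our knowledge was open for $n \geq 3$ even on a fixed surface: \textit{is the curvature of a harmonic bundle bounded in $L^1$, independently of the Higgs field?}

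\subsection{Summary of the paper}

We answer this question affirmatively, with a bound that is purely topological. Poles cause no additional difficulty, so we fix an effective divisor $D$ on a compact Riemann surface $X$ of genus $g$. A \textit{harmonic bundle on $(X,D)$} is one on $X - D$ for which the eigenvalues of $\phi$ have poles bounded by $D$. No genericity is imposed on the spectral curve or on the behaviour at the poles.

\textbf{Theorem A.} \textit{(Theorem \ref{th main}). There is an absolute constant $C$ such that every harmonic bundle of rank $n$ on $(X,D)$ satisfies}
\[
\int_{X - D} |F_h| \leq C n^5 \max\{2g - 2 + \deg D, \, 0\}.
\]

The linear growth in the genus cannot be improved, and $L^1$ cannot be replaced by $L^p$ for any $p>1$ (Remark \ref{re sharp}). We make no claim that the power of $n$ is optimal. For harmonic maps, the theorem takes the following form.

\textbf{Corollary B.} \textit{(Corollary \ref{co maps}). Let $g \geq 2$ and consider an equivariant harmonic map from the universal cover of $X$ to a symmetric space $M$ of noncompact type. Let $\kappa \leq 0$ be the sectional curvature of $M$ on the tangent planes of the map, and let $dA$ be the induced area. Then}
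\[
\int_X \sqrt{-\kappa} \, dA \leq C_M (g-1).
\]

The Gauss-Bonnet formula controls only the integral of $-\kappa$. In higher rank this is a weaker statement, since a harmonic map of large energy can be nearly tangent to flats on a set of very large area.

Let us outline the proof. On a branched cover of $X$, we put $\phi$ in triangular form, with eigenvalues $\lambda_i$ and strictly upper triangular part $N$. Let $\beta$ be the second fundamental form of the filtration, and set $\lambda_{ij} = \lambda_i - \lambda_j$. The off-diagonal part of Hitchin's equations becomes
\begin{equation}
\label{eq dirac intro}
\begin{pmatrix} \nabla_{\zb} & -\lambda_{ij} \\ -\bar\lambda_{ij} & \nabla_z \end{pmatrix}
\begin{pmatrix} N_{ij} \\ \beta_{ij} \end{pmatrix}
= \text{terms quadratic in } (N,\beta).
\end{equation}
The matrix on the left is Hitchin's \textit{Dirac-Higgs operator} \cite{hitchin_dirac, blaavand} for the scalar Higgs field $\lambda_{ij}$. A degree computation bounds $(N,\beta)$ in $L^2$, and thus bounds the right hand side in $L^1$. The ingredients of this step, namely triangularisation and the Chern-Weil formula for invariant subbundles, go back to Simpson \cite{simpson_vhs, simpson_noncompact}.

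The $L^2$-bound does not control the curvature, which contains the linear terms $\bar\lambda_{ij}N_{ij}$ with arbitrarily large coefficients. To handle these, we use a different metric for each pair $(i,j)$, the flat metric $|\lambda_{ij}|^2$, in which the operator \eqref{eq dirac intro} has mass one. We show that it obeys an $L^1$-estimate outside a set of bounded area. The other eigenvalues enter only through the ratios $\lambda_{kl}/\lambda_{ij}$, which are meromorphic functions of bounded degree. For this reason we never need to compare the sizes of the eigenvalues, or to find local models for their collisions.

The same estimates apply to arbitrary sequences of solutions. We group the eigenvalues into clusters of bounded diameter, and define the \textit{centred Higgs field} $\phi'$ by subtracting from each cluster its mean.

\textbf{Theorem C.} \textit{(Theorem \ref{th compactness}). Assume $2g-2+\deg D > 0$. Every sequence of harmonic bundles of rank $n$ on $(X,D)$ has a subsequence whose connections and centred Higgs fields converge, away from a finite set $Z$, to a harmonic bundle with meromorphic characteristic polynomial. Moreover, as measures on $X$,}
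\[
|F_{h_k}| \longrightarrow |F_{h_\infty}| + \sum_{x \in Z} m_x \, \delta_x, \qquad 0 \leq m_x < \infty.
\]

The convergence away from $Z$ is of the kind found in \cite{taubes_psl, mochizuki, he}. The control at the points of $Z$ is supplied by Theorem A.

Since Theorem A is uniform in the complex structure, it can be averaged over families of curves. This gives our last result.

\textbf{Theorem D.} \textit{(Theorem \ref{th projective}). Let $X \subset \PP^N$ be a projective manifold of dimension $m$, with Fubini-Study form $\omega$ and hyperplane class $H$. The harmonic metric on any semisimple local system of rank $n$ satisfies}
\[
\int_X |F_h| \, \omega^m \leq C_m \, n^5 \max\big\{ (K_X + (m-1)H) \cdot H^{m-1}, \, 0 \big\}.
\]

Our methods depend on holomorphic filtrations. They do not address the analogous question on general Riemannian manifolds of dimension three or four.

\subsection{Structure}

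Section \ref{se cameral} introduces the cameral cover and the filtration that it carries. Section \ref{se dirac} derives the Dirac-Higgs system and proves the $L^2$-bound for its solution. Section \ref{se curvature} contains the $L^1$-estimate, from which Theorem A and Corollary B follow. The two remaining sections are applications: Section \ref{se compactness} treats sequences of solutions, and Section \ref{se projective} treats higher dimensions.

\subsection{Notation and conventions}

Endomorphisms are measured in the norm $|T|^2 = \tr(TT^*)$. The letter $C$ stands for an absolute constant, independent in particular of the rank, whose value may change from line to line. We write $U_r \subset \CC$ for the open disc of radius $r$ about the origin. In a local coordinate $z = x+iy$, we set $\Delta = \partial_x^2 + \partial_y^2$, and use the same symbol for the corresponding operator built from a unitary connection. A holomorphic $1$-form and its coefficient in the coordinate $z$ are denoted by the same letter.

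Until Section \ref{se projective}, $X$ is a compact connected Riemann surface of genus $g$, the divisor $D \geq 0$ is possibly zero, and
\[
L := K_X(D), \qquad \ell := \deg L = 2g-2+\deg D.
\]
Note that $\deg D \leq 3\ell$ whenever $\ell > 0$.

\section{Harmonic bundles and cameral covers}
\label{se cameral}

This section recalls two results of Simpson and constructs the cover of $X$ on which our estimates take place.

\subsection{Hitchin's equations}

Let $(E,\phi,h)$ be a harmonic bundle on a Riemann surface, with Chern connection $\nabla^h$. Writing $\phi = f\,dz$, the holomorphicity of $\phi$ and the equation \eqref{eq hitchin intro} read
\begin{equation}
\label{eq hitchin}
[\nabla^h_{\zb}, f] = 0, \qquad [\nabla^h_z, \nabla^h_{\zb}] + [f,f^*] = 0.
\end{equation}
We normalise the \textit{curvature measure} as
\[
|F_h| := \big|[f,f^*]\big| \, dx\,dy.
\]
It is independent of the coordinate. Harmonic bundles and their curvature measures pull back under holomorphic maps.

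Let $I \subset E$ be a $\phi$-invariant holomorphic subbundle with orthogonal projection $\pi$, and let $s$ be a local holomorphic frame of $\det I$. Since $\tr(\pi[f,f^*]) = |\pi f (1-\pi)|^2$, the formula for the curvature of a subbundle gives
\begin{equation}
\label{eq chern-weil}
\tfrac14 \Delta \log |s|^2 = |\pi \nabla^h_{\zb} (1-\pi)|^2 + |\pi f (1-\pi)|^2 \geq 0.
\end{equation}
This is the pointwise form of the Chern-Weil formula in \cite[Lemma 3.2]{simpson_vhs}. The second result is Simpson's main estimate, which we need only at the poles.

\begin{proposition}
\label{pr simpson}
(\cite{simpson_noncompact}, \cite[Proposition 2.1]{mochizuki}). Consider a harmonic bundle of rank $n$ on $U_r$ such that the eigenvalues of $f$ have modulus at most $M$. Then $|f(0)| \leq c_n(M + r^{-1})$, where $c_n$ depends only on $n$.
\end{proposition}

\begin{definition}
A \textit{harmonic bundle on $(X,D)$} is a harmonic bundle on $X-D$ such that, for each $j$, the coefficient of degree $j$ in the characteristic polynomial of $\phi$ extends to a holomorphic section of $L^j$ on $X$.
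\end{definition}

Near a point of multiplicity $m \geq 1$ in $D$, the eigenvalues of $f$ are $O(|z|^{-m})$. Proposition \ref{pr simpson}, applied to the disc of radius $|z|/2$ about $z$, then gives $|f| = O(|z|^{-m})$. In other words, $\phi$ is a \textit{bounded} section of $\End(E) \otimes L$, for any smooth metric on $L$.

\subsection{Triangularisation}
\label{se triangularisation}

Fix a harmonic bundle of rank $n$ on $(X,D)$. Let $p : Y \to X$ be the connected Galois cover defined by the splitting field of the characteristic polynomial. This is a normalised component of Donagi's cameral cover \cite{donagi}. We denote its degree by $d$ and its genus by $g_Y$, and set $T = p^{-1}(D)$. The eigenvalues of $\phi$, listed with multiplicity, are holomorphic sections $\lambda_1, \dots, \lambda_n$ of $p^*L$. We also regard them as meromorphic $1$-forms on $Y$, with poles bounded by $p^*D$.

\begin{lemma}
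\label{le genus}
Assume $\ell > 0$. The cover $p$ has at most $n(n-1)\ell$ branch points, and
\[
2g_Y - 2 + d \deg D \leq n^2 d\ell.
\]
\end{lemma}

\begin{proof}
Take the product of $\lambda_i - \lambda_j$ over all ordered pairs for which this difference is not identically zero. It is Galois invariant, so it defines a non-zero section of $L^m$ with $m \leq n(n-1)$. Over a point where this section does not vanish, the distinct eigenvalues take distinct values. The inertia group then fixes each $\lambda_i$, and so is trivial. This bounds the number of branch points. The Riemann-Hurwitz formula gives $2g_Y - 2 + d\deg D \leq d\ell + dn(n-1)\ell$.
\end{proof}

\begin{definition}
\label{de triangular}
A \textit{triangularisation} of a harmonic bundle on a Riemann surface consists of holomorphic $1$-forms $\lambda_1,\dots,\lambda_n$ and holomorphic subbundles $0 = E_0 \subset E_1 \subset \dots \subset E_n = E$ such that $(f - \lambda_k)E_k \subset E_{k-1}$. The quotients $E_k/E_{k-1}$ may have any rank, including zero.
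\end{definition}

We keep the notation $(E,\phi,h)$ for the pullback to $Y - T$. It has the triangularisation
\begin{equation}
\label{eq filtration}
E_k := \ker P_k, \qquad P_k := (\phi - \lambda_1) \cdots (\phi - \lambda_k) : E \longrightarrow E \otimes p^*L^k.
\end{equation}
Indeed, the kernel sheaves are saturated, hence are subbundles, and $E_n = E$ by the Cayley-Hamilton theorem. A matrix can be put in triangular form with its eigenvalues in any order, so $P_k$ has rank at most $n-k$.

\section{The Dirac-Higgs system}
\label{se dirac}

This section expresses Hitchin's equations in terms of a triangularisation. We then show that the resulting spinor is bounded in $L^2$ by a topological quantity.

\subsection{Equations of first and second order}

Consider a triangularised harmonic bundle on a coordinate disc. Let $V_i$ be the orthogonal complement of $E_{i-1}$ in $E_i$. With respect to $E = \bigoplus V_i$, write
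\[
f = \Lambda + N, \qquad \nabla^h_{\zb} = \nabla_{\zb} + \beta, \qquad \nabla^h_z = \nabla_z - \beta^*.
\]
Here $\nabla$ is a block diagonal unitary connection, $\Lambda$ acts on $V_i$ as the scalar $\lambda_i$, and $N, \beta$ are strictly upper triangular. We denote the component of an endomorphism in $\Hom(V_j,V_i)$ by the subscript $ij$, and define
\[
\psi = (N,\beta), \qquad \lambda_{ij} = \lambda_i - \lambda_j, \qquad e = |\psi|^2, \qquad u = |\nabla \psi|^2 + \sum_{i<j} |\lambda_{ij}|^2 |\psi_{ij}|^2.
\]
The forms $N\,dz$ and $\beta\,d\zb$ are independent of the coordinate, and therefore so are the measures $e\,dx\,dy$ and $|\lambda_{ij}||\psi_{ij}|\,dx\,dy$. Expanding the commutator $[f,f^*]$ gives
\begin{equation}
\label{eq pointwise}
\big|[f,f^*]\big| \leq 2e + 2\sum_{i<j} |\lambda_{ij}| |\psi_{ij}|.
\end{equation}

\begin{proposition}
\label{pr dirac}
Let $S_0$ and $S_+$ be the block diagonal and strictly upper triangular parts of $S = [N,N^*] + [\beta,\beta^*]$. Then
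\begin{equation}
\label{eq dirac}
\nabla_{\zb} N = [\Lambda,\beta] + [N,\beta], \qquad
\nabla_z \beta = [\Lambda^*,N] - S_+, \qquad
[\nabla_z,\nabla_{\zb}] = -S_0.
\end{equation}
\end{proposition}

\begin{proof}
Since $\nabla_{\zb}\Lambda = 0$, the first identity is the first equation in \eqref{eq hitchin}. The second equation in \eqref{eq hitchin} expands as
\[
[\nabla_z,\nabla_{\zb}] + \nabla_z\beta + \nabla_{\zb}\beta^* + S + [N,\Lambda^*] + [\Lambda,N^*] = 0.
\]
Its strictly upper triangular and block diagonal parts are the other two identities.
\end{proof}

The first two identities, taken component by component, form the system \eqref{eq dirac intro}. We next square the Dirac-Higgs operator. It is essential here that the error term involves the eigenvalues only through $u$.

\begin{lemma}
\label{le second order}
For $i<j$, one has
\begin{equation}
\label{eq second order}
\tfrac14 \Delta \psi_{ij} = |\lambda_{ij}|^2 \psi_{ij} + \big(\lambda_{ij}' \beta_{ij}, \ \overline{\lambda_{ij}'} N_{ij}\big) + R_{ij},
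\end{equation}
where $\lambda_{ij}' = \partial_z \lambda_{ij}$ and $|R| \leq C\sqrt{e}\,(\sqrt{u} + e)$.
\end{lemma}

\begin{proof}
By the third identity in \eqref{eq dirac}, on endomorphisms we have
\[
\tfrac14\Delta = \nabla_z\nabla_{\zb} + \tfrac12 \ad S_0 = \nabla_{\zb}\nabla_z - \tfrac12 \ad S_0.
\]
Apply the first expression to $N$ and the second to $\beta$, and substitute from \eqref{eq dirac}. The result is \eqref{eq second order} with
\[
R = \Big( -[\Lambda,S_+] + \nabla_z[N,\beta] + \tfrac12[S_0,N], \ \ [\Lambda^*,[N,\beta]] - \nabla_{\zb}S_+ - \tfrac12[S_0,\beta] \Big).
\]
The operators $\nabla$, $\ad\Lambda$ and $\ad\Lambda^*$ are derivations that commute with projection onto each block. Furthermore, any endomorphism $A$ satisfies
\[
|[\Lambda,A]|^2 = |[\Lambda^*,A]|^2 = |[\Lambda,A^*]|^2 = \sum_{i,j} |\lambda_{ij}|^2|A_{ij}|^2.
\]
Hence the terms of $R$ that contain $S_0$ are bounded by $Ce^{3/2}$, and the others by $C\sqrt{eu}$.
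\end{proof}

\subsection{The degree bound}

We now return to the cameral cover, with the triangularisation \eqref{eq filtration}.

\begin{proposition}
\label{pr L2}
One has
\[
\int_{Y-T} e \, dx\,dy \leq \frac{\pi (n^3-n)}{6} \, d \max\{\ell, 0\}.
\]
\end{proposition}

\begin{proof}
Set $e_k = \sum_{i \leq k < j} |\psi_{ij}|^2$, so that $e \leq e_1 + \dots + e_{n-1}$. Fix $k$, and let $r \leq n-k$ be the generic rank of $P_k$. If $r = 0$, then $E_k = E$ and $e_k = 0$. Otherwise, let $I \subset E$ be the subbundle such that $I \otimes p^*L^k$ is the saturation of the image of $P_k$. It is $\phi$-invariant, and $P_k$ induces a non-zero holomorphic section
\[
s \in H^0\big(Y-T, \ \det(E)^{-1} \otimes \det(E_k) \otimes \det(I) \otimes p^*L^{rk}\big).
\]
In a local holomorphic frame of $p^*L$, consider the function $v = \log|s|^2$. The right hand side of \eqref{eq chern-weil} vanishes for $E$, equals $e_k$ for $E_k$, and is non-negative for $I$. Therefore $v$ is subharmonic on the complement of $T$, with $\frac14\Delta v \geq e_k$.

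Since $\phi$ is a bounded section of $\End(E) \otimes p^*L$, the function $|s| = |\wedge^r P_k|$ is bounded near $T$. So $v$ extends subharmonically across $T$. The local measures $\frac{1}{4\pi}\Delta v$ then glue to a positive measure on $Y$, whose mass is $\deg p^*L^{rk}$ by the Poincar\'e-Lelong formula. We conclude that
\[
\int_{Y-T} e_k \, dx\,dy \leq \pi r k d \ell \leq \pi k(n-k) \, d \max\{\ell,0\}.
\]
Summing over $k$ gives the claim.
\end{proof}

\section{The total curvature}
\label{se curvature}

This section proves Theorem A. In view of \eqref{eq pointwise} and Proposition \ref{pr L2}, it remains to integrate the terms that are linear in $\psi$.

\subsection{The main theorem}

The following is the key estimate of the paper.

\begin{proposition}
\label{pr L1}
Assume $\ell>0$. For every pair of indices $a<b$,
\[
\int_{Y-T} |\lambda_{ab}| \, |\psi_{ab}| \, dx\,dy \leq C n^3 d \ell.
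\]
\end{proposition}

Its proof occupies Sections \ref{se local} and \ref{se averaging}. We first record what it implies.

\begin{theorem}
\label{th main}
Every harmonic bundle of rank $n$ on $(X,D)$ satisfies
\[
\int_{X-D} |F_h| \leq C n^5 \max\{\ell,0\}.
\]
\end{theorem}

\begin{proof}
If $\ell \leq 0$, then $\psi = 0$ by Proposition \ref{pr L2}, so $F_h = 0$. If $\ell>0$, we integrate \eqref{eq pointwise} over $Y-T$ and apply Propositions \ref{pr L2} and \ref{pr L1}. There are fewer than $n^2$ pairs of indices, so
\[
d \int_{X-D} |F_h| = \int_{Y-T} |F_h| \leq Cn^5 d\ell. \qedhere
\]
\end{proof}

\begin{corollary}
\label{co maps}
Let $M$ be a symmetric space of noncompact type with its Killing metric, and let $G$ be the identity component of its isometry group. Let $g \geq 2$, and let $w : \widetilde X \to M$ be a harmonic map, equivariant under a representation $\pi_1(X) \to G$. Denote by $dA$ the induced area, and by $\kappa$ the sectional curvature of $M$ on the image of $dw$, with $\kappa = 0$ where $dw$ is not injective. Then
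\[
\int_X \sqrt{-\kappa}\,dA \leq C_M(g-1),
\]
where $C_M$ depends only on $M$.
\end{corollary}

\begin{proof}
In the adjoint representation, $w$ defines a harmonic bundle of rank $\dim G$. Up to a fixed constant, the vectors $w_x$ and $w_y$ are identified with $f+f^*$ and $i(f-f^*)$, whose commutator is $-2i[f,f^*]$. The sectional curvature of $M$ satisfies $-\kappa\,|w_x \wedge w_y|^2 = |[w_x,w_y]|^2$. Thus $\sqrt{-\kappa}\,dA$ is a fixed multiple of $|F_h|$.
\end{proof}

\begin{remark}
\label{re sharp}
For the uniformising Higgs bundle $K_X^{1/2} \oplus K_X^{-1/2}$, formula \eqref{eq chern-weil} gives $\int_X|F_h| = \sqrt2\,\pi(g-1)$. The dependence on the genus in Theorem \ref{th main} is therefore optimal. Along a generic ray in rank two, the curvature concentrates at the zeros of $\det\phi$ on the scale $t^{-2/3}$, with non-zero mass \cite{MSWW}. Its $L^p$-norm is therefore unbounded for every $p>1$.
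\end{remark}

\subsection{Local estimates}
\label{se local}

We use the mean value inequality of Heinz, in the following form.

\begin{lemma}
\label{le heinz}
(\cite[Lemma 4.3.2]{mcduff&salamon}). There is an absolute constant $\varepsilon_0>0$ with the following property. Let $w \geq 0$ be a $C^2$-function on $U_r$ such that $\Delta w \geq -cw^2$ and $c\int_{U_r} w \leq \varepsilon_0$, for some $c>0$. Then $w(0) \leq \frac{8}{\pi r^2}\int_{U_r} w$.
\end{lemma}

For a meromorphic function $\tau$, let $\sigma(\tau) = |\tau'|^2/(1+|\tau|^2)^2$ be the square of its spherical derivative.

\begin{proposition}
\label{pr local}
There is an absolute constant $\varepsilon>0$ for which the following hold.
\begin{enumerate}
\item If $\tau$ is holomorphic on $U_4$ and $\int_{U_4}\sigma(\tau) \leq \varepsilon$, then $|\tau'| \leq \frac12(1+|\tau|^2)$ on $U_3$.

\item Consider a triangularised harmonic bundle on $U_3$ such that
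\begin{equation}
\label{eq hypothesis}
\int_{U_3} e \leq \varepsilon, \qquad |\lambda_{ij}'| \leq \tfrac12\big(1+|\lambda_{ij}|^2\big) \quad \text{for all } i,j.
\end{equation}
Then $e \leq C$ on $U_2$, and
\[
\int_{U_1} \big(u + |R| + |R|^2\big) \leq C\int_{U_2} e.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Where $\sigma = \sigma(\tau)$ is positive, it satisfies $\Delta\log\sigma = -8\sigma$. By continuity, $\Delta\sigma \geq -8\sigma^2$ everywhere. The first claim follows from Lemma \ref{le heinz} on discs of radius one, provided that $8\varepsilon \leq \min\{\varepsilon_0, \pi/4\}$.

For the second claim, pair \eqref{eq second order} with $\psi_{ij}$ and sum over $i<j$. Using \eqref{eq hypothesis}, we obtain
\begin{align*}
\tfrac12\Delta e
& \geq |\nabla\psi|^2 + 4\sum_{i<j}\big(|\lambda_{ij}|^2 - |\lambda_{ij}'|\big)|\psi_{ij}|^2 - 4|R|\sqrt e \\
& \geq u - 2e - Ce(\sqrt u + e).
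\end{align*}
Absorbing the term $e\sqrt u$, we find an absolute constant $c$ such that
\begin{equation}
\label{eq bochner}
\Delta e \geq u - c(e+e^2).
\end{equation}
In particular, $w = 1+e$ satisfies $\Delta w \geq -cw^2$. Fix $r<1$ with $2\pi r^2c \leq \varepsilon_0$, and require that $\varepsilon \leq \pi r^2$. On any disc of radius $r$ centred in $U_2$ we have $\int w \leq 2\pi r^2$, so Lemma \ref{le heinz} gives $w \leq 16$ on $U_2$.

Consequently, \eqref{eq bochner} gives $u \leq \Delta e + Ce$ on $U_2$. Integrating against a cutoff function yields $\int_{U_1}u \leq C\int_{U_2}e$. Finally, the bound on $e$ and Lemma \ref{le second order} give $|R| + |R|^2 \leq C(e+u)$ on $U_2$.
\end{proof}

\subsection{Averaging over translations}
\label{se averaging}

Fix $a<b$ and assume that $\ell>0$. We may also assume that the meromorphic $1$-form $\alpha = \lambda_{ab}$ on $Y$ is not identically zero. Let $W \subset Y$ consist of the zeros of $\alpha$ together with the points of $T$ that are not poles of $\alpha$, and set $Y^\circ = Y - (W \cup T)$.

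On $Y^\circ$ we use only coordinates in which $\alpha = dz$. These differ by translations, so $\psi$, $e$, $u$, $R$ and $\Delta$ are globally defined there. The flat metric $|\alpha|^2$ is complete on the complement of the poles, with cone angle $2\pi(1+\ord_y\alpha)$ at $y \in W$. Let $dA$ be its area form, and let $\varrho(y)$ be the distance from $y$ to $W$, which is infinite if $W$ is empty. Our task is to bound $\int_{Y^\circ}|\psi_{ab}|\,dA$.

If $\varrho(y)>r$, there is a unique holomorphic map $U_r \to Y^\circ$, written $v \mapsto y+v$, that sends $0$ to $y$ and pulls $\alpha$ back to $dv$. This map need not be injective, as the surface may contain very thin cylinders. However, for a fixed $v \in U_r$, the translation $y \mapsto y+v$ is injective and preserves area. By Fubini's theorem, any measurable $\theta \geq 0$ thus satisfies
\begin{equation}
\label{eq fubini}
\int_{\varrho>r} \Big( \int_{U_r}\theta(y+v)\,d^2v \Big) dA(y) \leq \pi r^2\int_{Y^\circ}\theta\,dA.
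\end{equation}
With $\varepsilon$ as in Proposition \ref{pr local}, define the \textit{good set} to be
\[
\mathcal G := \Big\{ y \ : \ \varrho(y)>4, \ \ \int_{U_4}\Theta(y+v)\,d^2v \leq \varepsilon \Big\}, \qquad \Theta := e + \sum_{i<j}\sigma(\lambda_{ij}/\alpha),
\]
and denote by $\mathcal B = Y^\circ - \mathcal G$ its complement.

\begin{lemma}
\label{le area}
One has $\Area(\mathcal B) \leq Cn^3d\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{le genus}, the form $\alpha$ has at most $n^2d\ell$ zeros, counted with multiplicity. The set $T$ has at most $3d\ell$ points. Each point with $\varrho \leq 4$ is joined to a nearest point of $W$ by a straight segment, so
\[
\Area\{\varrho \leq 4\} \leq 16\pi\sum_{y \in W}(1+\ord_y\alpha) \leq Cn^2d\ell.
\]
Next, $\lambda_{ij}/\alpha$ is a ratio of two sections of $p^*L$, hence a meromorphic function of degree at most $d\ell$. The integral of $\sigma(\lambda_{ij}/\alpha)$ is $\pi$ times this degree. Together with Proposition \ref{pr L2}, this gives $\int\Theta\,dA \leq Cn^3d\ell$. By \eqref{eq fubini} and Chebyshev's inequality, the set $\mathcal B \cap \{\varrho>4\}$ has area at most $16\pi\varepsilon^{-1}\int\Theta\,dA$.
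\end{proof}

Fix, once and for all, a smooth function $\gamma \geq 0$ with compact support in $U_1$ and with integral one. For $\varrho(y)>1$, define
\[
\eta(y) := \int_{U_1}\gamma(v)\,\mathbf 1_{\mathcal G}(y+v)\,d^2v.
\]
This vanishes where $1<\varrho \leq 3$. Extending by zero, we obtain a smooth function $\eta : Y^\circ \to [0,1]$.

\begin{lemma}
\label{le cutoff}
The function $\zeta = 1-\eta+|d\eta|+|\Delta\eta|$ and the error term $R$ satisfy
\[
\int_{Y^\circ}\zeta^2\,dA \leq Cn^3d\ell, \qquad \int_{Y^\circ}\eta\,|R|\,dA \leq Cn^3d\ell.
\]
\end{lemma}

\begin{proof}
In a flat coordinate, $1-\eta$ is the convolution of $\mathbf 1_{\mathcal B}$ with a fixed smooth function. Hence $\zeta \leq C$ everywhere, and
\[
\zeta(y) \leq C\int_{U_1}\mathbf 1_{\mathcal B}(y+v)\,d^2v \qquad \text{whenever } \varrho(y)>1.
\]
Points with $\varrho \leq 1$ lie in $\mathcal B$. By \eqref{eq fubini} we get $\int\zeta^2\,dA \leq C\Area(\mathcal B)$, and Lemma \ref{le area} gives the first bound.

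For $y \in \mathcal G$, pull the triangularised harmonic bundle back to $U_4$ along $v \mapsto y+v$. In this coordinate, the differences of the eigenvalues are the functions $\lambda_{ij}/\alpha$. The definition of $\mathcal G$ and the first part of Proposition \ref{pr local} show that \eqref{eq hypothesis} holds. The second part of that proposition, followed by \eqref{eq fubini}, then gives
\begin{align*}
\int_{Y^\circ}\eta\,|R|\,dA
& = \int_{\mathcal G}\int_{U_1}\gamma(v)\,|R|(y-v)\,d^2v\,dA(y) \\
& \leq C\int_{\mathcal G}\int_{U_2}e(y+v)\,d^2v\,dA(y) \ \leq \ C\int_{Y^\circ}e\,dA.
\end{align*}
The second bound now follows from Proposition \ref{pr L2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr L1}]
In flat coordinates we have $\lambda_{ab} = 1$, so \eqref{eq second order} reduces to $\Delta\psi_{ab} = 4\psi_{ab} + 4R_{ab}$. For $t>0$, Kato's inequality gives
\[
\Delta\sqrt{|\psi_{ab}|^2+t^2} \ \geq \ \frac{\mathrm{Re}\langle\Delta\psi_{ab},\psi_{ab}\rangle}{\sqrt{|\psi_{ab}|^2+t^2}} \ \geq \ \frac{4|\psi_{ab}|^2}{\sqrt{|\psi_{ab}|^2+t^2}} - 4|R|.
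\]
Integrate against a smooth function $\xi \geq 0$ with compact support in $Y^\circ$, and let $t \to 0$. This yields
\begin{equation}
\label{eq kato}
\int\xi\,|\psi_{ab}|\,dA \leq \tfrac14\int|\Delta\xi|\,|\psi_{ab}|\,dA + \int\xi\,|R|\,dA.
\end{equation}
We claim that \eqref{eq kato} holds for $\xi = \eta$. Since $\eta$ vanishes near $W$, only the poles of $\alpha$ require attention. In a holomorphic coordinate $q$ centred at a pole, one has $|\alpha/dq| \geq c/|q|$ for some $c>0$. Let $\chi_s$ be a rescaled cutoff function that vanishes on $|q| \leq s$ at each pole, and equals one outside the discs $|q| \leq 2s$. In the flat metric, $\sup|d\chi_s|$ and $\|\Delta\chi_s\|_{L^2}$ stay bounded as $s \to 0$. Moreover, $d\eta \in L^2$ by Lemma \ref{le cutoff}.

Now take $\xi = \eta\chi_s$ in \eqref{eq kato}. By the Cauchy-Schwarz inequality, the terms containing derivatives of $\chi_s$ are at most a fixed multiple of the $L^2$-norm of $\psi$ on the discs $|q| \leq 2s$. This norm tends to zero by Proposition \ref{pr L2}, and Fatou's lemma proves the claim.

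Adding $\int(1-\eta)|\psi_{ab}|\,dA$ to both sides, we arrive at
\[
\int_{Y^\circ}|\psi_{ab}|\,dA \leq \int_{Y^\circ}\big(\zeta\,|\psi_{ab}| + \eta\,|R|\big)dA \leq \int_{Y^\circ}\big(\zeta^2 + e + \eta\,|R|\big)dA.
\]
By Lemma \ref{le cutoff} and Proposition \ref{pr L2}, the right hand side is at most $Cn^3d\ell$.
\end{proof}

\section{Sequences of harmonic bundles}
\label{se compactness}

This section proves Theorem C. We assume that $\ell>0$, and fix an arbitrary sequence $(E_k,\phi_k,h_k)$ of harmonic bundles of rank $n$ on $(X,D)$. Here $k$ always indexes the sequence. Let $p_k : Y_k \to X$ be the cameral covers, of degree $d_k$.

\subsection{Centred Higgs fields}
\label{se centred}

After passing to a subsequence, we can arrange the following.
\begin{itemize}
\item The branch points of $p_k$ converge to at most $n(n-1)\ell$ points of $X$, by Lemma \ref{le genus}.

\item The polynomials $\det(t-\ad\phi_k)$, rescaled to have unit norm in the finite dimensional space $\bigoplus_{j \leq n^2}H^0(X,L^j)\,t^{n^2-j}$, converge to a non-zero polynomial $Q$.

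\item The measures $\mu_k = d_k^{-1}p_{k,*}(e\,dx\,dy)$ converge weakly to a measure $\mu$ of mass at most $Cn^3\ell$, by Proposition \ref{pr L2}.
\end{itemize}
Define $Z \subset X$ to be the union of the support of $D$, the limits of the branch points, the zeros of the leading coefficient of $Q$, and the points with $\mu(\{x\}) \geq \varepsilon$. It has at most $Cn^3\ell$ elements.

The roots of $\det(t-\ad\phi_k)$ are the differences $\lambda_{ij}$. On a compact subset of $X-Z$, Rouch\'e's theorem shows that $\deg Q$ of these converge uniformly to the roots of $Q$, whilst the others tend uniformly to infinity. For large $k$, having a difference of the first kind is an equivalence relation on the eigenvalues. We call its classes \textit{clusters}.

\begin{definition}
For a cluster $c$, let $m_c$ be the mean of its eigenvalues, counted with multiplicity, and let $\Pi_c$ be the spectral projection of $\phi_k$ onto the sum of their generalised eigenspaces. The \textit{centred Higgs field} is
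\[
\phi_k' := \phi_k - \sum_c m_c\,\Pi_c.
\]
\end{definition}

On each relatively compact open subset of $X-Z$, this is a holomorphic Higgs field, defined for all large $k$.

\begin{proposition}
\label{pr centred}
The fields $\phi_k'$ are locally uniformly bounded on $X-Z$, and
\[
F_{h_k} + [\phi_k',\phi_k'^*] \longrightarrow 0 \qquad \text{in } L^2_{loc}(X-Z).
\]
\end{proposition}

\begin{proof}
Given $x \notin Z$, choose a small closed coordinate disc about $x$, disjoint from $Z$, whose $\mu$-measure is less than $\varepsilon$. For large $k$, the cover $Y_k$ is trivial over this disc. As $\mu_k$ is an average over the sheets, there is a sheet on which $\int e\,dx\,dy \leq \varepsilon$. We use the triangularisation on that sheet and omit $k$ from the notation.

By continuity, each $\lambda_{ij}$ is either bounded on the whole disc or uniformly large on it. In the first case $\lambda_{ij}'$ is bounded on a smaller disc. In the second case $\lambda_{ij}'/\lambda_{ij}^2 = -(1/\lambda_{ij})'$ tends to zero there. Hence, after shrinking the disc and rescaling it to $U_3$, the hypothesis \eqref{eq hypothesis} holds for all large $k$. By Proposition \ref{pr local}, on $U_1$ the field $\psi$ is uniformly bounded, and $\lambda_{ij}\psi_{ij}$ and $R$ are bounded in $L^2$.

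Suppose that $i<j$ lie in different clusters. Then $\psi_{ij} \to 0$ in $L^2(U_1)$. Pair \eqref{eq second order} with $\chi^2\psi_{ij}$, for a cutoff function $\chi$ supported in $U_1$, and integrate by parts. With \eqref{eq hypothesis}, this gives
\[
\tfrac12\int\chi^2|\lambda_{ij}|^2|\psi_{ij}|^2 \leq \int\big(\tfrac12\chi^2+\tfrac14|d\chi|^2\big)|\psi_{ij}|^2 + \int\chi^2|R|\,|\psi_{ij}| \longrightarrow 0.
\]
Write $f = f_0+N_1$, where $N_1$ consists of the blocks of $N$ that join different clusters. We have shown that $N_1$ and $[\Lambda,N_1]$ tend to zero in $L^2(U_{1/2})$. As $N$ is bounded, it follows that
\begin{equation}
\label{eq decouple}
[f,f^*]-[f_0,f_0^*] \longrightarrow 0 \qquad \text{in } L^2(U_{1/2}).
\end{equation}
The endomorphism $f_0$ preserves the mutually orthogonal summands $\bigoplus_{i \in c}V_i$. Subtracting $m_c$ on each summand gives a bounded endomorphism $f_0'$ such that $[f_0',f_0'^*] = [f_0,f_0^*]$.

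It remains to compare $f_0'$ with the coefficient $f'$ of $\phi'$. Fix a constant $r$ larger than $1+|N|+|\lambda_i-m_c|$ on $U_1$, for all large $k$, all clusters $c$ and all $i \in c$. For large $k$, the resolvents of $f$ and of $f_0$ have operator norm at most one on each circle $|t-m_c| = r$. Therefore
\[
f'-f_0' = \sum_c\frac{1}{2\pi i}\oint_{|t-m_c|=r}(t-m_c)\,(t-f)^{-1}N_1(t-f_0)^{-1}\,dt
\]
has norm at most $nr^2|N_1|$. So $f'$ is bounded, and \eqref{eq decouple} gives $[f,f^*]-[f',f'^*] \to 0$ in $L^2(U_{1/2})$.
\end{proof}

\subsection{The limit}

We combine Proposition \ref{pr centred} with Uhlenbeck's weak compactness theorem \cite{uhlenbeck}, in its form for a punctured surface \cite[Theorem A$'$]{wehrheim}. It states that a sequence of unitary connections with curvature bounded in $L^2_{loc}$ has a subsequence that converges weakly in $W^{1,2}_{loc}$ after gauge transformations.

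\begin{theorem}
\label{th compactness}
After passing to a subsequence, there exist a set $Z \subset X$ of at most $Cn^3\ell$ points, a harmonic bundle $(E_\infty,\phi_\infty,h_\infty)$ on $X-Z$, and unitary isomorphisms $E_k \cong E_\infty$ over $X-Z$, with the following properties.
\begin{enumerate}
\item The Chern connections converge weakly in $W^{1,2}_{loc}$ and the centred Higgs fields converge locally uniformly, to $\nabla^{h_\infty}$ and $\phi_\infty$ respectively.

\item The characteristic polynomial of $\phi_\infty$ is meromorphic on $X$.

\item There are numbers $m_x \geq 0$ such that $|F_{h_k}|$ converges weakly on $X$ to the measure $|F_{h_\infty}| + \sum_{x \in Z}m_x\delta_x$. Its total mass is at most $Cn^5\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $Z$ as in Section \ref{se centred}. The bundles $E_k$ are smoothly trivial on $X-Z$, and their curvatures are bounded in $L^2_{loc}$ by Proposition \ref{pr centred}. So the connections subconverge as stated. In a local trivialisation, the connection forms $A_k$ are bounded in every $L^p$ with $p<\infty$, and $\bar\partial\phi_k' = -[A_k^{0,1},\phi_k']$. Hence $\phi_k'$ is bounded in $W^{1,p}_{loc}$, and a subsequence converges locally uniformly to some $\phi_\infty$.

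Proposition \ref{pr centred} now shows that $F_{h_k} \to -[\phi_\infty,\phi_\infty^*]$ strongly in $L^2_{loc}$. The limit is thus a weak solution of Hitchin's equations, and is smooth in a Coulomb gauge by elliptic regularity. This proves the first property.

Each eigenvalue of $\phi_k'$ is an average of differences $\lambda_{ij}$ within one cluster. Each eigenvalue of $\phi_\infty$ is therefore an average of roots of $Q$, and so grows at most polynomially at the points of $Z$. This proves the second property.

Finally, Theorem \ref{th main} bounds the masses of the measures $|F_{h_k}|$, so a subsequence converges weakly on $X$. By the strong convergence of the curvature, the limit agrees with $|F_{h_\infty}|$ on $X-Z$. What remains is a non-negative measure supported on $Z$.
\end{proof}

\section{Projective manifolds}
\label{se projective}

This section extends Theorem \ref{th main} to higher dimensions by averaging over linear sections. Let $X \subset \PP^N$ be a connected projective manifold of dimension $m \geq 2$, with hyperplane class $H$. Normalise the Fubini-Study form $\omega$ to represent $H$.

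Here a harmonic bundle is a Higgs bundle with a Hermitian metric such that $\nabla^h+\phi+\phi^*$ is flat. Its curvature $F_h = -[\phi,\phi^*]$ is of type $(1,1)$, and its restriction to any curve is again a harmonic bundle. Every semisimple local system on $X$ arises in this way \cite{corlette, simpson_higgs}, so Theorem D is the case $D=0$ of the following statement.

\begin{theorem}
\label{th projective}
Let $D$ be an effective divisor on $X$. Consider a harmonic bundle of rank $n$ on $X-D$ such that, for each $j$, the coefficient of degree $j$ in its characteristic polynomial extends to a section of $\Sym^j\Omega_X \otimes \Oo_X(jD)$. Then
\[
\int_{X-D}|F_h|\,\omega^m \leq C_m\,n^5\max\big\{(K_X+D+(m-1)H)\cdot H^{m-1}, \, 0\big\},
\]
where $|F_h|$ is the pointwise norm with respect to $\omega$ and $h$, and $C_m$ depends only on $m$.
\end{theorem}

\begin{proof}
Let $\Gr$ be the Grassmannian of linear subspaces $P \subset \PP^N$ of codimension $m-1$, with its invariant probability measure. For almost every $P$, the intersection $X_P = X \cap P$ is a smooth connected curve, not contained in $D$. By adjunction,
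\[
\deg K_{X_P}(D) = (K_X+D+(m-1)H)\cdot H^{m-1} =: \ell.
\]
Define a function on the projectivised tangent bundle of $X-D$ by $\theta([v]) = |F_h(v,\bar v)|/|v|^2$. Theorem \ref{th main}, applied on $X_P$, gives
\begin{equation}
\label{eq slice}
\int_{X_P}\theta(TX_P)\,\omega \leq Cn^5\max\{\ell,0\}.
\end{equation}
Let $\bar\theta(x)$ be the mean of $\theta$ over $\PP(T_xX)$. We have the Crofton formula (compare \cite{howard})
\begin{equation}
\label{eq crofton}
\int_{\Gr}\Big(\int_{X_P}\theta(TX_P)\,\omega\Big)dP = \int_X\bar\theta\,\omega^m.
\end{equation}
To verify it, apply the coarea formula to the two projections from the manifold of pairs $(x,P)$ with $x \in X_P$. The Jacobians depend only on the position of $T_xX$ and $T_xP$ in $T_x\PP^N$, up to unitary transformations. So the left hand side integrates $\theta$ against $\omega^m$ and a unitarily invariant measure on each $\PP(T_xX)$, whose mass is independent of $x$. For $\theta = 1$ both sides of \eqref{eq crofton} equal $\deg X$, so this mass is one.

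A sesquilinear form is determined by its values on the diagonal. Consequently, in a unitary frame, each component of $F_h$ is the integral of $F_h(v,\bar v)$ over the unit sphere against a bounded function that depends only on $m$ and on the component. This gives $|F_h| \leq C_m\bar\theta$. The theorem now follows from \eqref{eq slice} and \eqref{eq crofton}.
\end{proof}

\end{document}
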